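# Khovanov homology and the adjunction inequality for Stein surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an adjunction inequality for Rasmussen's invariant in every Stein domain, over every field. It implies the conjecture of Ren and Willis that Stein 2-handlebodies have nonzero Khovanov skein lasagna modules. It also gives a proof, without gauge theory, of the classical adjunction inequality for Stein surfaces. As an application, we detect an exotic smooth structure on $(S^1\times S^3)\,\#\,4\mathbb{CP}^2\,\#\,16\overline{\mathbb{CP}}{}^2$. The main tool is a filtration, defined by rotation numbers, on the Lee complex of a link in a thickened surface.

## 1. Introduction

Imori, Sano, Sato and Taniguchi [ISST] show that one filtered chain map induces the cobordism maps of both Khovanov homology and singular instanton homology. Their work continues a program of Kronheimer and Mrowka [KM], behind which lies a basic question. Do Khovanov's cobordism maps, through Rasmussen's invariant $s$ [Ra], bound the genus of surfaces in general 4-manifolds, as gauge theory does? We answer this for Stein domains.

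### Previous results

Genus bounds from $s$ in $\#^k\overline{\mathbb{CP}}{}^2$ were proved by Manolescu, Marengon, Sarkar and Willis [MMSW] for null-homologous surfaces, and by Ren [Re] in general.

Ren and Willis [RW] defined invariants $s(X;\alpha)\in\mathbb Z\cup\{-\infty\}$, for $\alpha\in H_2(X)$, from the Lee deformation of the skein lasagna module $\mathcal S^2_0(X)$ of [MWW]. They proved finiteness for 2-handlebodies with sufficiently negative framings. For a knot trace $X_n(K)$, their diagrammatic criterion requires $n<-2n_-(K)$, where $n_-(K)$ is the minimal number of negative crossings, or else $K$ positive and $n\le0$. This gave the first analysis-free detection of exotic compact orientable 4-manifolds; see also [Na].

They conjectured that every Stein 2-handlebody has $s(X;0)>-\infty$ and $\mathcal S_0^2(X)\neq0$ [RW, Conjecture 6.19]. Zhu [Z] recently proved an analogue for Floer lasagna modules.

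### Results

Fix a field. Let $s$ be Rasmussen's invariant over that field, extended to oriented links as in [BW]. Let $B$ be a ball in the interior of an oriented 4-manifold $X$. Identify $\partial B$ with $S^3$, oriented as part of the boundary of $X\setminus\operatorname{int}B$. We say that a nonempty link $L\subset S^3$ *bounds $\Sigma$ in $X$* if $\Sigma\subset X\setminus \operatorname{int}B$ is a smooth compact oriented surface, with no closed components, and $\partial\Sigma=L$. It has a class $[\Sigma]\in H_2(X,B)=H_2(X)$.

**Theorem A.** *Let $X$ be a Stein domain of real dimension four. Suppose $L$ bounds $\Sigma$ in $X$, and put $\alpha=[\Sigma]$. Then*
$$
s(L)\le\begin{cases}1-\chi(\Sigma)&\text{if }\alpha=0,\\ -1-\chi(\Sigma)-\alpha^2-|\langle c_1(X),\alpha\rangle|&\text{if }\alpha\ne0.\end{cases}
$$

**Corollary B.** *Let $X$ be obtained from $B^4$ by attaching 2-handles along a Legendrian link with framings $tb-1$. Then, over $\mathbb Q$,*
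$$\mathcal S_0^2(X)\ne0,\qquad s(X;0)=0,\qquad s(X;\alpha)\ge|\langle c_1(X),\alpha\rangle|+2\quad(\alpha\neq0).$$

This proves the conjecture stated above. It includes manifolds with $b_2^+>0$, such as $X_1(T_{2,5})$. Ren and Willis also proposed a clause about $s(X_n(K);1)$, which would bound the shake genus below by $s(K)/2$. We obtain that bound only when the slice–Bennequin inequality is sharp for a suitable Legendrian representative of $K$; see §4.

**Corollary C.** *A closed connected oriented surface of genus $g$ in a Stein domain, representing $\alpha\ne0$, satisfies $2g-2\ge\alpha^2+|\langle c_1(X),\alpha\rangle|$.*

This inequality is known from Seiberg–Witten theory [LM, AM, OS]. The new point is that it follows from Khovanov homology. Lambert-Cole proposed a different gauge-theory-free route to adjunction inequalities [LC1]; see also the correction [LC2] to the paper on which it builds.

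**Theorem D.** *For each $N\ge2$ there is a closed oriented smooth 4-manifold $X_N$ with the following properties.*

1. *It is homeomorphic but not diffeomorphic to $(S^1\times S^3)\,\#\,2N\,\mathbb{CP}^2\,\#\,8N\,\overline{\mathbb{CP}}{}^2$.*
2. *If $L$ bounds $\Sigma$ in $X_N$, then $s(L)\le1-\chi(\Sigma)-[\Sigma]^2$.*

I know of no earlier closed manifold with $b_2^+>0$ for which (2) was established. In (1), the only smooth obstruction used is Theorem A. I claim no priority for detecting closed exotic manifolds by Khovanov homology: [To] cites a 2026 OpenAI preprint, *Exotic four-spheres detected by Khovanov homology*, which I have not seen.

### Method

A Stein domain is a Lefschetz fibration over the disc, with some fibre $F$. A surface in it gives a cobordism in $F\times I\times I$ from a stack of twisted cables of the vanishing cycles. This is the cabling viewpoint of [MN, RW].

We filter the Lee complex of a link in $F\times I$ so that filtration levels add under stacking. The problem then reduces to one twisted cable in an annulus, which we handle by comparison with an unlink.

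The filtration is related to the annular filtrations of [GLW]. Its additivity was suggested by the multiplicativity of Turaev's coproduct on skein algebras [Tu].

## 2. A filtered complex for links in a thickened surface

All filtrations are finite and decreasing. The *level* of a vector is the largest index of a filtration step containing it. A linear map has *filtered degree $\ge r$* if it raises levels by at least $r$.

### 2.1. The Frobenius algebra

Extending the field $\Bbbk$ does not change $s$, so we assume that it contains $\zeta$ with $\zeta^2=-1$.

Let $A=\Bbbk e_+\oplus\Bbbk e_-$, where the $e_\pm$ are orthogonal idempotents and the counit is $e_\pm\mapsto\pm1$. Then $1=e_++e_-$ and $\Delta(e_\pm)=\pm e_\pm\otimes e_\pm$. Nonzero multiples of $1$ have level $1$, and all other nonzero vectors have level $-1$. This is the filtered algebra that defines $s$; see [Le, Ra, BN, MTV].

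We call the index $c=\pm1$ a *colour*. Put $\kappa_+=1$, $\kappa_-=\zeta$ and $u_c=\kappa_ce_c$. In the basis $u_c$, a merge or split of circles of colour $c$ is multiplication by $\kappa_c$. Merging different colours gives zero, and a birth is $\sum_c\kappa_c^{-1}u_c$.

### 2.2. Flat diagrams

Let $F$ be a compact connected oriented surface with $\partial F\neq\emptyset$. Fix a nowhere-zero vector field on $F$, which defines rotation numbers $\operatorname{rot}$ of oriented curves. Fix also a locally constant function $\beta:\partial F\to\mathbb Z$. Unless stated otherwise, $\beta=0$.

A *flat diagram* is a closed 1-manifold $\Gamma\subset\operatorname{int}F$. A *height function* is a locally constant function $\ell:F\setminus\Gamma\to\mathbb Z$ that extends $\beta$ and jumps by $\pm1$ across $\Gamma$. It orients $\Gamma$ with the higher side on the left, and we write $\operatorname{rot}(\ell)$ for the total rotation number. It also gives a circle between heights $y$ and $y+1$ the colour $(-1)^y$.

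We consider only diagrams with a checkerboard colouring extending $\beta$ modulo 2. For these, orientations correspond bijectively to colourings of the circles, and every saddle is a merge or a split. An orientation comes from a height function exactly when it represents a certain class in $H_1(F)$. This class is determined by $\beta$, and is zero when $\beta=0$.

Identify each height function with the corresponding product of vectors $u_c$. These span a subspace
$$\mathcal L(\Gamma)\subset A^{\otimes\pi_0\Gamma}.$$
Oriented cobordisms in $F\times I$ preserve homology classes, so the TQFT maps of $A$ preserve these subspaces.

Call a circle *trivial* if it bounds a disc. If $\Gamma$ has $t$ trivial circles and $\Gamma'$ is the union of the others, then
$$\mathcal L(\Gamma)=\mathcal L(\Gamma')\otimes A^{\otimes t}.$$
Filter $\mathcal L(\Gamma')$ by letting step $p$ be spanned by the height functions with $\operatorname{rot}\ge p$. Give $\mathcal L(\Gamma)$ the tensor product filtration.

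For a height function $\ell$, form $\hat\ell$ by replacing the factor $u_c$ of each counterclockwise trivial circle by $\kappa_c\cdot1$. Reversing such a circle lowers the heights on its disc by 2. Hence the vectors $\hat\ell$ form a basis adapted to the filtration, and
$$
\operatorname{level}(\hat\ell)=\operatorname{rot}(\ell),\qquad \hat\ell=\ell+(\text{a combination of pointwise smaller height functions}).\tag{1}
$$

**Lemma 1.** *A cobordism $S\subset F\times I$ of flat diagrams induces a map of filtered degree $\ge\chi(S)$.*

*Proof.* This is clear for isotopies, births and deaths. The three circles of a saddle bound a pair of pants in $F$, up to isotopy. There are three cases.

- If two are trivial, so is the third. The map is the product or coproduct of $A$. Both have filtered degree $\ge-1$, since $\Delta(1)=e_+\otimes1-1\otimes e_-$.
- If exactly one is trivial, the other two cobound an annulus. The total rotation number of the nontrivial circles is unchanged. One factor $A$, whose levels are $\pm1$, is created or destroyed.
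- If none is trivial, the total rotation number changes by $\pm1$. ∎

### 2.3. Link diagrams

For a link diagram $D$ on $F$, let $C(D)=\bigoplus_v\mathcal L(D_v)$ be the cube complex, with homological degree $|v|$. For signs, assign an exterior symbol $\xi_p$ to each crossing $p$. The vertex $v$ carries the wedge of the symbols of its 1-resolved crossings, and $d=\sum_p\xi_p\wedge(\text{saddle at }p)$.

By Lemma 1, level plus homological degree defines a filtration by subcomplexes. We write $\operatorname{gr}$ for its associated graded complex. Each homology group inherits levels from the cycles.

We may also choose *marks* $q\in F\setminus D$ with integer bounds $b_q$. Let $C_\le(D)$ be the subcomplex spanned by the height functions with $\ell(q)\le b_q$ at every mark. By (1), it is also spanned by the corresponding vectors $\hat\ell$.

The following three facts carry over from [Le, Ra, BN].

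**(F1) Generators.** The complex $C(D)$ is a direct sum of subcomplexes indexed by the heights of the regions of $D$. Around a crossing, the heights have one of two forms.

- They are $y,y+1,y+2,y+1$. The orientation continues through the crossing, and only the oriented resolution occurs.
- They are $y,y+1,y,y+1$. We call the crossing *singular*. Both resolutions occur, and the saddle between them is an isomorphism.

Summands with a singular crossing are acyclic. So $H(C(D))$ has a basis $x_o$, indexed by the orientations $o$ that come from height functions. The degree of $x_o$ is the number of negative crossings of $o$. The same holds for $C_\le$ and $C/C_\le$, with the appropriate subsets of orientations.

**(F2) Reidemeister moves.** Bar-Natan's equivalences and homotopies are linear combinations of cobordisms supported in a disc. By Lemma 1, they give filtered homotopy equivalences that preserve level plus writhe. If the disc contains no mark, they pass to $C_\le$ and $C/C_\le$. They preserve heights outside the disc, so they send each $x_o$ to a nonzero multiple of the corresponding generator.

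**(F3) Link cobordisms.** A movie of an oriented cobordism $S\subset F\times I\times I$ from $D$ to $D'$ gives a map on homology of filtered degree
$$\ge\chi(S)+\operatorname{wr}(D)-\operatorname{wr}(D').$$
The image of $x_o$ is a sum with one term for each orientation of $S$ extending $o$. That term is a nonzero multiple of the generator at the other end. This follows by composing the elementary maps.

For a link $L$ drawn in a disc, $C(L)$ is the usual filtered complex, and
$$s(L)=\operatorname{level}(x_o)+\operatorname{wr}(L)+1.\tag{2}$$
If $\bar o$ is the opposite orientation, then
$$\text{some }x_o+\mu\, x_{\bar o}\text{ has level}\ \ge\operatorname{level}(x_o)+2.\tag{3}$$
Here is the usual argument for (3), which works over any field. Exchanging the colours commutes with merges and anticommutes with splits. So, with a suitable sign at each vertex, it is a chain map. On $\operatorname{gr}$ it acts by a sign depending only on level and degree. Finally, all levels in a given degree have the same parity.

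## 3. Two kinds of satellite

Start with a *core* diagram on $F$, with oriented components $\gamma_1,\dots,\gamma_m$. On each component choose a point whose right-hand side can be joined to $\partial F$ without crossing the diagram.

Let $T=(T_1,\dots,T_m)$, where $T_i$ is an $(n_i,n_i)$-tangle diagram. Form $D(T)$ by replacing $\gamma_i$ with a *band* of $n_i$ parallel strands and inserting $T_i$ in a *box* at the chosen point. Each crossing of the core becomes a rectangular *block* of crossings. The *weights* of an orientation of $D(T)$ are the algebraic numbers of strands in the bands.

Fix integers $w_i$ with $0\le w_i\le n_i$ and $w_i\equiv n_i \pmod 2$.

We compare $D(T)$ with the closures of the $T_i$ in an annulus. Give the annulus the vector field tangent to its circles. Give it boundary heights $0$ on the right and $w_i$ on the left. Write $C_{w_i}(T_i)$ for the resulting complex, and $\mathcal L_{w_i}(Z_i)$ when the tangle is a crossingless tangle $Z_i$. Nontrivial circles in the annulus contribute level zero.

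We define a complex $M(T)$ in two settings.

**The stack.** Each $\gamma_i$ is simple and homologically nontrivial, $\gamma_i$ passes over $\gamma_j$ for $i>j$, and $\sum w_i[\gamma_i]=0$ in $H_1(F)$. Put
$$\rho=\sum_i w_i\operatorname{rot}(\gamma_i).$$

Every component of $F\setminus\gamma_i$ meets $\partial F$. We may therefore isotope $\gamma_i$, within its own layer, to send one finger from each of its sides into a collar of $\partial F$. Choose the fingers to be disjoint in the collar, and keep the rest of the curves outside it.

Put marks $q_i^\pm$ inside the two fingertips. An orientation with weights $w'$ then has height $\pm w_i'$ at $q_i^\pm$. Impose the bounds $\pm w_i$ there, and set
$$M(T)=C_\le(D(T)).$$
Its generators $x_o$ are exactly those with weights $w$.

**The curl.** Here $F$ is a disc, $m=1$, and the core is a counterclockwise circle with one small positive kink. Put a mark at the centre, with bound $w-1$, and set
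$$M(T)=C(D(T))/C_\le(D(T)).$$
Its generators are those with weight at least $w$.

In both settings, let $Z$ be a tuple of crossingless tangles. All generators of $M(Z)$ with weights $w$ have the same degree $h_0$, which depends on the $n_i$ and $w_i$ but not on $Z$. Write $\mathbf 1$ for the tuple of identity tangles.

**Lemma 2.** *For the stack, $H^h(\operatorname{gr}M(Z))=0$ when $h\ne h_0$. Every nonzero class in $H(M(\mathbf 1))$ has level $\rho$.*

*Proof.* Filter $\operatorname{gr}M(Z)$ by the sum of the heights of the regions of $D(Z)$. By (1), the leading differential sends $\hat\ell$ to those terms of $d\ell$ whose rotation number is $\operatorname{rot}(\ell)-1$, with hats added. This leading complex splits according to heights, as in (F1).

At a singular crossing, the orientation has a source on one strand and a sink on the other. So there are two types, according to whether the over-strand has the source.

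The resolution joining the two high corners has rotation number one less than the other resolution. For exactly one of the two types, it is the 1-resolution. At a crossing of that type, the leading differential contains the saddle isomorphism, and the summand is acyclic.

If any singular crossing occurs, then both types occur. Indeed, take the highest layer involved in a singular crossing. It has no self-crossings, so it is the over-strand at all its singular crossings. Sources and sinks alternate along each of its circles, so it has both.

Thus only the orientations of $D(Z)$ survive. They all have degree $h_0$. When $Z=\mathbf 1$, they all have rotation number $\rho$, because oriented resolution preserves total rotation number. ∎

The next proof uses the familiar technique of sliding turnbacks through twists; compare [Ro].

**Lemma 3.** *For the curl, $H^h(\operatorname{gr}M(Z))=0$ when $h>h_0=(n^2-w^2)/2$. Every nonzero class in $H(M(\mathbf 1))$ has level $\le0$.*

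*Proof.* We first prove a claim in Bar-Natan's homotopy category.

*Claim.* The complex of the positive half twist on $n$ strands is an iterated extension of crossingless tangles $E$ without closed circles. None has a level shift. If $E$ has $n-2j$ through-strands, it lies in degree at most $j(n-j)$.

We use induction on $n$. The half twist on $n$ strands is the half twist on $n-1$ strands, followed by passing the last strand over all the others. This operation preserves extensions, so we may apply it to a single piece $E$ with $k=n-1-2j$ through-strands.

Slide the new strand to the middle of $E$. This takes $j$ Reidemeister II moves, which contribute a degree shift of $j$ and no level shift. Now resolve the $k$ remaining crossings. No closed circle appears.

The all-zero resolution has $n-2j$ through-strands, and its degree is at most $j(n-1-j)+j=j(n-j)$. Every other resolution has at most $n-2(j+1)$ through-strands, and its degree is at most
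$$j(n-j)+k=(j+1)(n-j-1).$$
Since $j(n-j)$ increases for $j\le n/2$, the claim follows.

The $n$-cable of a positive kink is isotopic to two half twists together with a positive kink on each strand. So $M(Z)$ is an iterated extension of pieces given by closures of tangles $EE'Z$ around the mark. These have level shift $-n$ and degree at most $j(n-j)+j'(n-j')$.

Such a piece is nonzero only if at least $w$ circles surround the mark. In that case $j,j'\le(n-w)/2$, and its degree is at most $h_0$.

For $Z=\mathbf 1$, at most $n-2\max(j,j')$ circles surround the mark. Every other circle uses an upper turnback of $E$ or $E'$, so there are at most $j+j'$ of them. Thus there are at most $n$ circles in all, and the shifted levels are at most $0$. ∎

Put $H(Z)=H^{h_0}(M(Z))$ and $\mathcal L(Z)=\bigotimes_i\mathcal L_{w_i}(Z_i)$. Both have bases indexed by the orientations with weights $w$. Denote these bases by $x_o$ and $u_o$.

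**Lemma 4.** *There are signs $\psi(o)$, depending only on the directions of the strands in the bands, such that the maps*
$$\theta_Z:H(Z)\to\mathcal L(Z),\qquad x_o\mapsto\psi(o)u_o,$$
*have the following properties. They commute with saddles in the boxes. For the stack, they lower levels by exactly $\rho$. For the curl, they have filtered degree $\ge0$.*

*Proof.* Heights in a box agree with heights in the annulus, since both are zero on the right. A saddle in a box preserves the directions in the bands. It acts by the same scalar, $\kappa_c$ or $0$, on both sides. So the first property holds for any $\psi$.

Now simplify $D(Z)$. A closed circle inside a box splits off as a tensor factor $A$. If a box has no closed circle and its tangle is not the identity, it has a turnback joining two adjacent upper endpoints. Retract this turnback along the band until it re-enters the box from below. This uses only Reidemeister II moves away from the marks, and it removes two strands from the band.

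Repeating these steps leaves identity tangles, possibly on fewer strands. If the annular closures of $Z$ have $t$ trivial circles, we obtain a level-preserving isomorphism
$$
\Phi_Z:H(\mathbf 1)\otimes A^{\otimes t}\to H(Z),\qquad x_{o'}\otimes u_{o''}\mapsto\lambda_Z(o)\,x_o.\tag{4}
$$
Here $o'$ and $o''$ are the restrictions of $o$ to the nontrivial and trivial circles, and $\lambda_Z(o)\neq0$ by (F2). Likewise $\mathcal L(Z)=\mathcal L(\mathbf 1)\otimes A^{\otimes t}$, with $\mathcal L(\mathbf 1)$ in level zero.

Lemma 7, proved in §6, provides $\psi$ such that $\lambda_Z(o)\psi(o)$ depends only on $Z$ and $o'$. In characteristic two this is automatic, since we may work over $\mathbb F_2$.

Then $\theta_Z\Phi_Z$ is the tensor product of an isomorphism $H(\mathbf 1)\to\mathcal L(\mathbf 1)$ with the identity of $A^{\otimes t}$. Lemmas 2 and 3 give the assertions about levels. ∎

**Proposition 5.** *For any tangles $T$, there is a map*
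$$\Theta:H(M(T))\to\bigotimes_iH(C_{w_i}(T_i))$$
*that sends each generator with weights $w$ to the corresponding generator, up to sign, and kills the other generators. For the stack, it is an isomorphism lowering levels by exactly $\rho$. For the curl, it has filtered degree $\ge0$.*

*Proof.* The complex $M(T)$ is the total complex of a cube whose vertices are the complexes $M(Z)$, where $Z$ runs over the resolutions of $T$.

Let $\tau M(Z)\subset M(Z)$ consist of all chains in degrees below $h_0$ and the cycles in degree $h_0$. We have filtered maps
$$M(Z)\longleftarrow\tau M(Z)\longrightarrow H(Z),$$
and they commute strictly with the edge maps of the cube.

By Lemmas 2 and 3, no filtration step of $M(Z)$ has homology above degree $h_0$. So the left map is a quasi-isomorphism on each filtration step.

For the stack, the filtration steps and the quotients by them have homology only in degree $h_0$. So in that case the right map is also a quasi-isomorphism on each step.

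Both statements pass to the total complexes. Invert the left map on homology, and compose with the right map and with $\theta$. For the curl, generators of weight greater than $w$ lie below degree $h_0$ in their vertex complex, so they map to zero. ∎

Let $R_n$ be the $n$-cable of a negative kink.

**Proposition 6.** *There is a class $z_{n,w}\in H(C_w(R_n))$ of level at least $n$ whose coefficient on every generator is nonzero.*

*Proof.* Use the curl with $T=R_n$. The two cabled kinks cancel away from the mark, leaving $n$ concentric circles and preserving the writhe. For these circles, $1^{\otimes n}$ has level $n$, and all its coefficients are nonzero. By (F2), it gives a class with the same properties in $H(M(R_n))$, of level at least $n$. Apply $\Theta$. ∎

## 4. Stein domains

We use the following standard description [LP, AO]. Every Stein domain is a *positive allowable Lefschetz fibration* (PALF). That is, it is obtained from $F\times D^2$ by attaching 2-handles along homologically nontrivial simple curves $\gamma_1,\dots,\gamma_m$ in distinct pages, with framing $-1$ relative to the page. Thus
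$$H_2(X)=\Big\{w\in\mathbb Z^m:\sum w_i[\gamma_i]=0\Big\}.$$
The fibration can be chosen compatibly with the Stein structure, up to deformation [Pl, GP]. Then, for any nowhere-zero vector field on $F$, we have [EO]
$$\langle c_1(X),w\rangle=\pm\sum_i w_i\operatorname{rot}(\gamma_i).\tag{5}$$
The overall sign is a matter of convention.

**Proof of Theorem A.** Write $D^2=I\times I$. Place the attaching curves at successive heights in the top face $F\times I\times\{1\}$, which has the boundary orientation. We may assume $B\subset F\times I\times I$.

Isotope $\Sigma$ to meet the $i$-th handle in $n_i$ parallel copies of its core. Remove these discs, and call the remaining surface $\Sigma_0$. With $n=\sum n_i$, we have $\chi(\Sigma_0)=\chi(\Sigma)-n$.

The new boundary of $\Sigma_0$ has the stacked diagram
$$D=D(R_{n_1},\dots,R_{n_m}).$$
Orient the $\gamma_i$ so that its weights $w_i$ are nonnegative. These weights are the coordinates of $\alpha$, so $\sum w_i[\gamma_i]=0$.

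The blackboard framing of $D$ is the framing induced by the cores. Consequently $\operatorname{wr}(D)=\alpha^2$. To see this, push $\Sigma$ off itself, using this framing over the cores and the Seifert framing along $L$. In a movie, each intersection point changes the signed number of crossings of the link over its push-off by the sign of that point.

Apply Proposition 5 to $\bigotimes_i z_{n_i,w_i}$, and then include $C_\le(D)$ into $C(D)$. We obtain $z\in H(C(D))$ such that
$$\operatorname{level}(z)\ge n+\rho,$$
and such that the coefficient of $z$ on a generator is nonzero exactly when that generator has weights $w$.

Remove a neighbourhood of an arc from $B$ to the top face, disjoint from $\Sigma_0$ and ending near $\partial F$. Now $L$ is a local link in the top face, split from $D$. Read from top to bottom, $\Sigma_0$ is a cobordism from $D\sqcup L$ to the empty link. Also $C(D\sqcup L)=C(D)\otimes C(L)$.

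Every component of $\Sigma_0$ meets $L$, so exactly one orientation of $\Sigma_0$ extends the orientation $o$ of $L$. That orientation has weights $w$ on $D$. By (F3), the image of $z\otimes x_o$ in $H(C(\emptyset))=\Bbbk$ is nonzero. It therefore has level zero. Using (F3) and (2), we get
$$0\ \ge\ (n+\rho)+(s(L)-1)+(\chi(\Sigma)-n)+\alpha^2.$$
Thus
$$s(L)\le1-\chi(\Sigma)-\alpha^2-\rho.$$
If $\alpha=0$, then $\rho=0$, and this is the assertion.

Suppose $\alpha\ne0$. The opposite orientation of $\Sigma_0$ has weights $-w\ne w$, so $z\otimes x_{\bar o}$ maps to zero. We may therefore replace $x_o$ by the class in (3), which improves the inequality by 2.

Reversing $\Sigma$ changes the sign of $\rho$ and leaves $s(L)$ unchanged. Formula (5) completes the proof. ∎

The proof applies to every PALF, with $c_1$ given by (5).

**Proof of Corollary C.** Remove a small ball centred on the surface. Then $L$ is the unknot and $\chi(\Sigma)=1-2g$. Apply Theorem A. ∎

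**Proof of Corollary B.** For $r\in\mathbb Z_{\ge0}^m$, form the cable of the attaching link with $\max(\alpha_i,0)+r_i$ positively oriented and $\max(-\alpha_i,0)+r_i$ negatively oriented copies of the $i$-th component. Let $L_r$ be its mirror, and let $n_r$ be its number of components. Ren and Willis prove [RW, §5.3] that
$$s(X;\alpha)=1-\alpha^2-\lim_{r\to\infty}\big(s(L_r)+n_r\big),\tag{6}$$
and that the expression in the limit is nondecreasing.

The link $L_r$ bounds $n_r$ disjoint core discs in $X$, with total class $\pm\alpha$. Theorem A therefore gives $s(X;0)\ge0$, together with the stated bound for $\alpha\ne0$.

The genus bound $2g\ge s(X;\alpha)+\alpha^2$ of [RW], applied to a trivial sphere, gives $s(X;0)\le0$. Finally, their rank inequality [RW, §5.1] shows that a 2-handlebody with finite $s(X;0)$ has $\mathcal S^2_0(X)\ne0$. ∎

As a special case, suppose a Legendrian representative of $K$ has $tb+|rot|+1=s(K)$, and let $n<tb$. Stabilize it $tb-1-n$ times so as to increase $|rot|$. Corollary B and the $r=0$ term of (6) then give $s(X_n(K);1)=s(K)-n$.

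## 5. Closed manifolds

We prove Theorem D. The construction uses a rearrangement of the chain relation from [BKM], which was applied to Stein fillings in [BV]. For the facts about mapping class groups, see [FM].

### Construction

Let $F$ have genus two and one boundary component $\delta$. View it as a neighbourhood of a chain of curves $c_1,\dots,c_4$, with positive Dehn twists $t_1,\dots,t_4$. Let $d_1,d_2$ be the boundary curves of a neighbourhood of $c_1\cup c_2\cup c_3$. Each is nonseparating. The chain relations give
$$t_\delta=(t_1t_2t_3t_4)^{10},\qquad t_{d_1}t_{d_2}=(t_1t_3t_2)^4 .$$
Put
$$P=t_2(t_1t_3t_2)^3=t_{d_1}t_{d_2}t_1^{-1}t_3^{-1},\qquad\varphi=t_\delta\,t_{d_1}^{-1}t_1 .$$

The twist $t_\delta$ is central, and all nonseparating twists are conjugate. So $\varphi$ is a product of positive nonseparating twists. Let $W$ be the corresponding PALF, and let $Y=\partial W$.

The pairs $(c_1,d_1)$ and $(d_2,c_3)$ each consist of disjoint curves with connected complement. Choose a diffeomorphism $f$, fixing $\partial F$, that takes the first pair to the second. Then
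$$\varphi P=t_\delta\,t_3^{-1}t_{d_2}=f\varphi f^{-1}.$$

Attach the ten Lefschetz handles of $P$ to $Y\times I$, and use $f$ to identify the new boundary open book with the old one. This gives a cobordism $V$ from $Y$ to $Y$. Write $V^k$ for its $k$-fold composite. By induction, $W\cup V^k$ is a PALF for every $k$.

Define $X_N$ by gluing together the two ends of $V^N$.

### The homeomorphism type

The group $\pi_1(F)$ is free on $c_1,\dots,c_4$, and it surjects onto $\pi_1(Y)$. Killing $c_1,c_2,c_3$ in $\pi_1(F)$ leaves $\mathbb Z$, detected by intersection with $d_2$. The first copy of $V$ kills these three curves. The second copy has a handle along $f(c_2)$, which meets $f(c_1)=d_2$ once.

Hence $V^k$ is simply connected for $k\ge2$. The infinite cyclic cover of $X_N$ is an increasing union of such pieces, so $\pi_1(X_N)=\mathbb Z$. Counting handles gives $b_2(X_N)=\chi(X_N)=10N$.

A neighbourhood of the binding sweeps out a copy of $T^2\times D^2$ in $X_1$. Regluing it so as to cap off the pages gives a genus-two Lefschetz fibration over $T^2$, with ten nonseparating vanishing cycles. By Matsumoto's formula [Ma], that fibration has signature $-\frac35\cdot10=-6$. Novikov additivity gives $\sigma(X_1)=-6$, and hence $\sigma(X_N)=-6N$.

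The intersection form of $X_1$ is odd, because its signature is not divisible by 8. Since $\pi_1=\mathbb Z$, every class in $H_2(X_1)$ is spherical. A sphere on which $w_2$ is nonzero lifts to $X_N$, so $X_N$ is odd as well.

Hambleton and Teichner [HT] prove that a closed oriented 4-manifold with $\pi_1=\mathbb Z$ and $b_2-|\sigma|\ge6$ is homeomorphic to the connected sum of $S^1\times S^3$ with a simply connected manifold. Here $b_2-|\sigma|=4N\ge8$. Freedman's classification [Fr] now gives the homeomorphism in part (1).

### The smooth structure

The standard manifold contains a smooth sphere of square $+1$. Such a sphere in $X_N$ would lift to some $V^k\subset W\cup V^k$. This contradicts the adjunction inequality for PALFs proved in §4. Since the signature is nonzero, there is no orientation-reversing diffeomorphism either. This proves part (1).

### The genus bound

Suppose $L$ bounds $\Sigma$ in $X_N$. Arrange that $B$ misses $Y$ and that $\Sigma$ meets $Y$ transversely, in a link $\Lambda$.

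Cut along $Y$, stack $k$ copies of the result, and add a copy of $V^2$ at each end. Since $V^2$ is simply connected, we can cap off the two end copies of $\Lambda$ by connected surfaces independent of $k$. Remove a small ball centred on each cap. If $\Lambda$ is empty, no caps are needed.

Join all the removed balls along arcs missing the surface. We obtain a surface $\Sigma_k$ in a PALF, with no closed components. Its boundary $L_k$ is the split union of $k$ copies of $L$ and at most two unknots. Up to constants independent of $k$,
$$s(L_k)=k\,(s(L)-1),\qquad\chi(\Sigma_k)=k\,\chi(\Sigma),\qquad[\Sigma_k]^2=k\,[\Sigma]^2 .$$
The first equality holds because $s-1$ is additive under split union. The last is the additivity of relative normal Euler numbers, once a framing of $\Lambda$ is fixed.

Apply Theorem A, divide by $k$, and let $k\to\infty$. This proves part (2). ∎

## 6. The sign lemma

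This section is needed only when $\operatorname{char}\Bbbk\ne2$. We use the notation of §3. Normalize $x_o$ as the product of the vectors $u_c$ on its oriented resolution, with the exterior symbols ordered block by block, and row by row within each block.

**Lemma 7.** *There is a function $\psi$ of the directions of the strands in the bands, with values $\pm1$, such that for every $Z$ the product $\lambda_Z(o)\psi(o)$ is unchanged by reversing a trivial circle of the annular closures.*

*Proof.* Number the strands of each band, and record their directions by bits $a_r\in\{0,1\}$. Put $N(a)=\sum_r ra_r \bmod 2$, and write $N_i$ for this quantity in band $i$.

The size and weight of a band determine $\sum_r a_r$. Below, "constant" means independent of the orientation once sizes and weights are fixed. We write $\doteq$ for equality up to a nonzero constant factor.

*Step 1: reordering.* Consider a block with row bits $a_r$ and column bits $b_j$. After complementing all the $b_j$ if necessary, the crossing $(r,j)$ is 1-resolved exactly when $a_r+b_j$ is odd.

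The multiset of the numbers of symbols in the rows is constant. So permuting blocks, or reversing the order within every row, changes only a constant sign.

Passing from row order to column order gives a sign with exponent
$$\sum_{r<r',\ j>j'}(a_r+b_j)(a_{r'}+b_{j'}).$$
The terms $a_ra_{r'}$ and $b_jb_{j'}$ have constant sum. Modulo 2, each of the two mixed sums has the form $(N(a)+\text{const})(N(b)+\text{const})$. The products $N(a)N(b)$ cancel, so the exponent is an affine function of $N(a)$ and $N(b)$.

*Step 2: one move.* The Reidemeister II map creating crossings $p,p'$ is
$$y\mapsto\xi_p\wedge y+\xi_{p'}\wedge(\text{birth}\circ\text{saddle})(y).$$
Discard the terms with singular crossings. If the two strands have different colours, the generator acquires the factor $\xi_p$. If both have colour $c$, it acquires the factor $(\kappa_c/\kappa_{-c})\xi_{p'}=-\zeta c\,\xi_{p'}$.

*Step 3: one block.* Push a turnback across $n'$ columns, creating rows $r,r+1$ with bits $a,1-a$. Let $J$ be the set of columns at which the two colours agree. It is one of the two level sets of $j\mapsto b_j$, and changing $a$ replaces it by its complement. So $|J|$ depends only on $a$, and $|J|\equiv n'a+\text{const}\pmod 2$.

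The colour of the turnback at column $j$ is $\pm(-1)^{r+j+a}$, with a sign fixed by the block. There are three contributions to the scalar.

- Step 2 contributes $\prod_{j\in J}\big(\mp\zeta(-1)^{r+j+a}\big)$.
- The new symbol lies in one row for $j\in J$, and in the other row for $j\notin J$. Sorting into rows contributes $(-1)^{\sum_{j\in J}j}$, times a sign depending only on $|J|$ and $n'$.
- Moving the new symbols past the earlier rows contributes $\doteq(-1)^{n'\sum_{r'<r}a_{r'}}$.

Their product is
$$\doteq\ \eta(a)\,(-1)^{\,n'\left(ra+\sum_{r'<r}a_{r'}\right)},$$
where $\eta$ is independent of $r$ and $(\eta(1)/\eta(0))^2=(-1)^{n'}$.

*Step 4: one retraction.* The sum of the numbers $n'$ met along a band is even. For the stack, this follows from $\sum w_j[\gamma_j]=0$. For the curl, the sum is $n+(n-2)$. So the factors from Step 3 multiply to $\doteq(\pm1)^a$.

Removing the turnback changes $N_i$ by $a+\text{const}$. Including the reorderings of Step 1, the scalar of one retraction in band $i$ is therefore
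$$\doteq(-1)^{\varepsilon a+\sum_j\varepsilon_jN_j}.\tag{7}$$
Here the $N_j$ are computed with the turnback removed. The exponents $\varepsilon,\varepsilon_j$ depend on $i$, the sizes and the weights, but not on $r$ or $Z$.

*Step 5: independence of the order.* Fix the orientation $o'$ of the nontrivial circles. Project $H(Z)$ onto the span of the generators extending $o'$. By (4), the smallest nonzero step of the image filtration is the line spanned by $\Phi_Z(x_{o'}\otimes1^{\otimes t})$.

This line is defined without reference to the retractions. Hence the ratios of the numbers $\lambda_Z(o)$, for orientations $o$ extending $o'$, do not depend on the order of the retractions.

*Step 6: the ratios.* To study a trivial circle of $Z_i$, perform all the retractions in band $i$ first. Let their bits be $a^{(1)},a^{(2)},\dots$.

After the $k$-th retraction, $N_i$ is the sum of the later bits and a function of $o'$. So (7) shows that $\lambda_Z(o)$ equals $(-1)^{\sum_k g_ka^{(k)}}$, times a factor unchanged by reversing trivial circles of $Z_i$. The exponents $g_k$ do not depend on $Z$.

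Suppose a $k$-th retraction can occur with weight $w_i$. Take $Z_i$ to consist of $k$ adjacent cup–cap pairs together with vertical strands. A given trivial circle can then be retracted either first or $k$-th. Step 5 gives $g_k\equiv g_1\pmod 2$. Call this common value $g^{(i)}$.

Now let $Z$ be arbitrary. A trivial circle using $2k$ strands of band $i$ takes $k$ retractions, and reversing it changes each of their bits. So reversing it multiplies $\lambda_Z$ by $(-1)^{kg^{(i)}}$.

Each retracted pair originally occupies positions of opposite parity. So the reversal changes $N_i$ by $k$ modulo 2. Therefore
$$\psi=(-1)^{\sum_i g^{(i)}N_i}$$
has the required property. ∎
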